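\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Uniformly bounded bases of CR functions]{Uniformly bounded orthonormal bases of CR functions on manifolds with circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact strongly pseudoconvex CR manifold with a transversal CR $S^1$-action, we construct orthonormal bases of all positive Fourier components whose elements are bounded by a single constant and equidistribute. For spheres, this solves in every dimension the bounded basis problem that Bourgain solved in $\C^2$ and $\C^3$. For circle bundles, it answers a question of Shiffman. The main tool is a theorem on Hilbert spaces which implies that every $d$-dimensional subspace of $\C^N$ has an orthonormal basis with all entries $O(d^{-1/2})$.
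\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact strongly pseudoconvex CR manifold of dimension $2n-1$ with a transversal CR $S^1$-action, and let $H^0_{b,m}(X)$ be the space of CR functions of weight $m$. Herrmann, Hsiao and Li \cite{HHL} expanded the Szeg\H{o} kernel $S_m(x,x)=\sum_j|f_j(x)|^2$, where $\{f_j\}$ is an orthonormal basis of $H^0_{b,m}(X)$, and used such bases as the coordinates of an equivariant embedding. Their expansion shows that the average of $|f_j(x)|^2$ over $j$ stays bounded as $m\to\infty$. It is an old problem whether the basis can be chosen so that each $f_j$ stays bounded. The problem has been studied in two cases.

Example I: $X$ is the unit sphere of $\C^n$, and $H^0_{b,m}(X)$ is the space $\mathcal P_m(\C^n)$ of homogeneous holomorphic polynomials of degree $m$. Ryll and Wojtaszczyk \cite{RW} found one $L^2$-normalized polynomial of each degree with sup norm at most $C2^n$. Bourgain constructed uniformly bounded orthonormal bases for $n=2$ in 1985 \cite{B85} and for $n=3$ some thirty years later \cite{B16}. He left $n\geq4$ open, and we know of no later solution.

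Example II: $X$ is the unit circle bundle in the dual of a positive line bundle $L\to M$, and $H^0_{b,m}(X)=H^0(M,L^m)$. Random orthonormal bases are bounded by $C\sqrt{\log m}$ \cite{SZ}. Shiffman \cite{Sh} asked for uniformly bounded bases, and constructed uniformly bounded orthonormal systems that span a fixed proportion of the dimension. Marzo and Ortega-Cerd\`a \cite{MO} raised the proportion to $1-\varepsilon$, with a bound depending on $\varepsilon$.

We solve the problem for every $X$. Write $d_m=\dim H^0_{b,m}(X)$. Let $dv_X$ be an invariant smooth volume form, and let $\mu_X$ be the contact volume normalized to have total mass one (see Section~\ref{s:setup}).

\begin{definition}
A sequence of orthonormal bases $\{f^m_j\}_{j=1}^{d_m}$ of the spaces $H^0_{b,m}(X)$ is uniformly bounded if $\sup_{m,j}\sup_X|f^m_j|<\infty$. It is equidistributed if, for every continuous function $a$ on $X$,
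\[
\max_{1\leq j\leq d_m}\Big|\int_Xa\,|f^m_j|^2\,dv_X-\int_Xa\,d\mu_X\Big|\longrightarrow0\qquad(m\to\infty).
\]
\end{definition}

\begin{theorem}\label{t:main}
Let $X$ be a compact connected strongly pseudoconvex CR manifold with a transversal CR $S^1$-action. Then the spaces $H^0_{b,m}(X)$, $m\geq1$, have orthonormal bases which are uniformly bounded and equidistributed.
\end{theorem}

For Bourgain's basis on $S^3$, equidistribution was proved by Han \cite{Han}. The boundedness in Theorem~\ref{t:main} is a case of the following result, which applies to all subspaces and assumes nothing about the Levi form.

\begin{theorem}\label{t:sub}
Let $X$ be a compact CR manifold of dimension $2n-1$ with a transversal CR $S^1$-action. There is a constant $C$ such that, for every $m\geq1$, every non-zero subspace $V\subset H^0_{b,m}(X)$ has an orthonormal basis $\{f_j\}$ with
\[
\sup_X|f_j|^2\leq C\,\frac{m^{n-1}}{\dim V}\qquad\text{for all } j .
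\]
\end{theorem}

On spheres we also determine the dependence on the dimension, up to a logarithm.

\begin{theorem}\label{t:sphere}
There is an absolute constant $C$ such that, for all $n\geq2$ and $m\geq1$, the space $\mathcal P_m(\C^n)$ has a basis $\{f_j\}$ which is orthonormal for the invariant probability measure on $S^{2n-1}$ and satisfies
\[
\sup_{S^{2n-1}}|f_j|\leq C\sqrt{n\log n}\qquad\text{for all } j.
\]
Every $f\in\mathcal P_m(\C^n)$ of $L^2$ norm one satisfies $\sup_{S^{2n-1}}|f|\geq\sqrt{(n-1)/e}$.
\end{theorem}

The first application answers Shiffman's question. The second strengthens the embedding theorem of \cite{HHL}; it applies in particular to compact quasi-regular Sasakian manifolds.

\begin{corollary}\label{c:line}
Let $L$ be an ample line bundle on a compact connected complex manifold $M$. For any smooth Hermitian metric on $L$ and any smooth volume form on $M$, the spaces $H^0(M,L^m)$ have orthonormal bases whose pointwise norms are bounded independently of $m$.
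\end{corollary}

\begin{corollary}\label{c:embed}
Let $X$ be as in Theorem~\ref{t:main}. There is a constant $C$ such that, for every $m_0$, there is a CR embedding $\Phi:X\to\C^N$ whose components are orthonormal in $L^2(X)$, are bounded by $C$, and lie in Fourier components of weights greater than $m_0$.
\end{corollary}

All of these results rest on one theorem about Hilbert spaces. Let $\K=\R$ or $\C$.

\begin{theorem}\label{t:flat}
There is an absolute constant $C_0$ with the following property. Let $H$ be a Hilbert space over $\K$ of dimension $d<\infty$, let $0<\lambda\leq1$, and let $(v_i)$ be a finite or countable family in $H$ with
\begin{equation}\label{e:system}
\sum_i|\ip{u}{v_i}|^2\leq|u|^2\quad\text{for all }u\in H,\qquad |v_i|^2\leq\lambda\quad\text{for all }i .
\end{equation}
Then $H$ has an orthonormal basis $b_1,\dots,b_d$ such that
\[
|\ip{b_j}{v_i}|^2\leq C_0\,\frac{\lambda\log(e/\lambda)}{d}\qquad\text{for all }i,j .
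\]
\end{theorem}

For $\lambda=1$ the second condition in \eqref{e:system} follows from the first. Taking for $v_i$ the projections of the coordinate vectors, we see that every $d$-dimensional subspace of $\K^N$ has an orthonormal basis with entries at most $\sqrt{C_0/d}$. For one unit vector in place of a basis, estimates of this form go back to Spencer \cite{Sp} and Gluskin \cite{Gl}.

The rest of this section describes the method and fixes notation. Theorem~\ref{t:flat} is proved in Section~\ref{s:flat}, which uses no CR geometry. Section~\ref{s:CR} contains the proofs of the other results, and two further applications.

\subsection{The idea of the proof of Theorem~\ref{t:main}}

The sup norm on $H^0_{b,m}(X)$ is controlled by Taylor coefficients at the points of a net of mesh $m^{-1/2}$. After normalization these functionals satisfy \eqref{e:system}. So boundedness reduces to Theorem~\ref{t:flat} and the estimate $d_m\geq cm^{n-1}$.

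Put $\|u\|_*=\sup_i|\ip{u}{v_i}|$. By a device of Olevskii \cite{Ol} (see also \cite{OP}), it is enough to find an orthonormal basis for which the sum $\sum_j\|b_j\|_*^2$ is small. We choose the vectors one at a time. When $r$ dimensions remain and $\lambda=1$, there is a next vector with $\|b\|_*^2\leq C/r$. This alone gives only $\sum_rC/r\approx C\log d$.

To remove the logarithm we also control the subspace that remains. We choose the vectors so that the projections of all the $v_i$ to this subspace shrink together: their squared lengths are halved each time $r$ drops by a fixed factor. The harmonic series then becomes a convergent one. This needs a supply of vectors of small norm $\|\cdot\|_*$ that point in all directions. We get it from a Gaussian measure restricted to an intersection of slabs, as in \cite{Gl}, and we bound its covariance from below by the Cram\'er--Rao inequality. The directions are selected by the standard method of exponential weights \cite{AHK}.

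For equidistribution we use the Szeg\H{o} kernel to split most of $H^0_{b,m}(X)$ into subspaces that live on small disjoint sets. We combine their bounded bases by a discrete Fourier transform, as is done with peak sections in \cite{Sh,MO}.

\subsection{Set up and terminology}\label{s:setup}

We use the conventions of \cite{HHL}. Let $(X,T^{1,0}X)$ be a compact CR manifold of dimension $2n-1\geq3$, and let $T$ generate an $S^1$-action on $X$. The action is CR if it preserves $T^{1,0}X$. It is transversal if $\C TX=\C T\oplus T^{1,0}X\oplus T^{0,1}X$. We put
\[
H^0_{b,m}(X)=\{u\in C^\infty(X):\ \overline\partial_bu=0,\ Tu=imu\}.
\]
These spaces have finite dimension. Let $\omega_0$ be the real one-form that annihilates $T^{1,0}X$ and has $\omega_0(T)=-1$. The manifold is strongly pseudoconvex if the Levi form $\mathcal L(U,\overline V)=\frac1{2i}\omega_0([U,\overline V])$ is positive definite.

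The $L^2$ norm for $dv_X$ is denoted by $\|\cdot\|$. We choose an invariant Hermitian metric on $T^{1,0}X$ which, with $T$ as a unit normal, induces $dv_X$, and we compute $\det\mathcal L$ with respect to it. In the strongly pseudoconvex case, $\mu_X$ is the probability measure proportional to $|\det\mathcal L|\,dv_X$.

In Theorem~\ref{t:main} we may assume that the action is effective, since dividing $S^1$ by the kernel only relabels the non-zero Fourier components. The set $X_{\rm reg}$ of points with trivial stabilizer then has full measure.

\subsection{Canonical local coordinates and the Szeg\H{o} kernel}

We shall use two known results.

\begin{theorem}[Baouendi--Rothschild--Treves \cite{BRT}]\label{t:BRT}
Near each point of a CR manifold with a transversal CR $S^1$-action there are coordinates $(z,\theta)\in\C^{n-1}\times\R$ and a smooth real function $\varphi(z)$ such that $T=\partial_\theta$ and the fields $\partial_{z_j}+i\varphi_{z_j}\partial_\theta$ span $T^{1,0}X$.
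\end{theorem}

In these coordinates each $u\in H^0_{b,m}(X)$ has the form
\begin{equation}\label{e:local}
u=e^{im\theta-m\varphi(z)}h(z),\qquad h\text{ holomorphic}.
\end{equation}
Let $S_m$ be the orthogonal projection onto $H^0_{b,m}(X)$, with kernel $S_m(x,y)$.

\begin{theorem}[\cite{HHL}]\label{t:HHL}
Let $X$ be as in Theorem~\ref{t:main}, with an effective action.
\begin{enumerate}
\item For $x\in X_{\rm reg}$ we have $m^{1-n}S_m(x,x)\to\frac12\pi^{-n}|\det\mathcal L_x|$.
\item If $A$ and $B$ are disjoint compact invariant sets, then $S_m(x,y)=O(m^{-\infty})$ uniformly on $A\times B$.
\end{enumerate}
\end{theorem}

Part (1) is contained in \cite[Theorem 2.6]{HHL}. For (2) see \cite[Lemmas 2.2 and 2.3]{HHL}: the function $S_m(x,y)$ is the $m$-th Fourier coefficient, along the orbit of $y$, of the full Szeg\H{o} kernel, which is smooth off the diagonal \cite{BS}.

\section{Flat orthonormal bases}\label{s:flat}

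\subsection{Some notation}

A finite family satisfying \eqref{e:system} is called a \emph{$\lambda$-system}. As above, $\|u\|_*=\max_i|\ip{u}{v_i}|$, and this is zero if the family is empty. Summing \eqref{e:system} over an orthonormal basis gives
\begin{equation}\label{e:trace}
\sum_i|v_i|^2\leq\dim H .
\end{equation}
The orthogonal projections of a $\lambda$-system to a subspace form a $\lambda$-system there, and they define the same seminorm $\|\cdot\|_*$ on that subspace. We write
\[
\beta(\lambda)=\lambda\log(e/\lambda).
\]
Then $\beta(\lambda)\geq\lambda$ and $\beta(2^{-k}\lambda)\leq(k+1)2^{-k}\beta(\lambda)$. Hence
\begin{equation}\label{e:sum}
\sum_{k\geq0}\beta(2^{-k}\lambda)\leq4\beta(\lambda).
\end{equation}
All constants in this section are absolute.

\subsection{Flat vectors in every direction}

\begin{lemma}\label{l:random}
Let $(v_i)$ be a $\lambda$-system in a real Euclidean space $H$. There is a random vector $g\in H$ such that $\|g\|_*^2\leq8\beta(\lambda)$ always, and
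\[
\frac1{15}\leq\E\ip gu^2\leq1\qquad\text{for every unit vector }u .
\]
\end{lemma}

\begin{proof}
We may assume that no $v_i$ is zero. For $t\in\R$ put $s=(|t|-1)_+$ and $W(t)=(1-s^3)_+^3$. The function $W$ is even and of class $C^2$. It equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. On $(-2,2)$ the function $V=-\log W$ satisfies
\[
V''(t)=\frac{18s}{1-s^3}+\frac{27s^4}{(1-s^3)^2}.
\]
Thus $W$ is log-concave, $V''$ is nondecreasing in $|t|$ and vanishes on $[-1,1]$, and $V''W\leq45$.

Put $a=\sqrt{2\beta(\lambda)}$, and let $g$ have the probability density
\[
\rho(g)=\mathrm{const}\cdot e^{-|g|^2/2}\prod_iW\big(\ip g{v_i}/a\big).
\]
Then $\|g\|_*\leq2a$, which is the first assertion.

\emph{Marginals.} Let $\gamma$ be the standard Gaussian measure on $\R$. For a unit vector $u$ and a set $J$ of indices, put
\[
h_J(t)=\int_{u^\perp}e^{-|y|^2/2}\prod_{i\in J}W\big(\ip{tu+y}{v_i}/a\big)\,dy .
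\]
Marginals of log-concave functions are log-concave, by Pr\'ekopa's theorem \cite{Pr}. Since $h_J$ is also even, it is nonincreasing in $|t|$. By Chebyshev's inequality for oppositely ordered functions, reweighting a probability measure on $\R$ by $h_J$ cannot increase the mean of a nonnegative function that is nondecreasing in $|t|$.

If $J$ contains all indices, the law of $\ip gu$ is proportional to $h_J\gamma$. Hence $\E\ip gu^2\leq1$.

Next take $u=v_i/|v_i|$, and let $J$ contain all indices except $i$. The law of $\ip gu$ is proportional to $h_J(t)W(|v_i|t/a)\,d\gamma(t)$. Put $\tau=a/\sqrt\lambda$, so that $\gamma\{|t|>\tau\}\leq e^{-\tau^2/2}=\lambda/e$. We obtain
\begin{equation}\label{e:V}
\E V''\big(\ip g{v_i}/a\big)\leq\frac{\int(V''W)(|v_i|t/a)\,d\gamma}{\int W(|v_i|t/a)\,d\gamma}\leq\frac{45\,\gamma\{|t|>\tau\}}{\gamma\{|t|\leq\tau\}}\leq27\lambda .
\end{equation}

\emph{The lower bound.} Let $u$ be any unit vector. The function $\rho$ is of class $C^2$ and decays rapidly together with its first two derivatives. These derivatives vanish wherever $\rho$ does. On $\{\rho>0\}$ we have
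\[
\frac{(\partial_u\rho)^2}{\rho}=\partial_u^2\rho+\rho\,\partial_u^2(-\log\rho).
\]
Integrate this identity. Using $\int\partial_u^2\rho=0$, \eqref{e:V}, \eqref{e:system} and $a^2\geq2\lambda$, we find
\[
\int_{\rho>0}\frac{(\partial_u\rho)^2}{\rho}=1+\frac1{a^2}\sum_i\ip u{v_i}^2\,\E V''\big(\ip g{v_i}/a\big)\leq1+\frac{27\lambda}{a^2}\leq15 .
\]
Integration by parts and the Cauchy--Schwarz inequality now give
\[
1=\Big(\int\ip gu\,\partial_u\rho\,dg\Big)^2\leq15\,\E\ip gu^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:one}
Let $(v_i)$ be a $\lambda$-system in a Hilbert space $H$ over $\K$ of dimension $r\geq1$. Let $B\neq0$ be a positive semidefinite operator on $H$. Then there is a unit vector $b$ with
\[
\|b\|_*^2\leq C_1\frac{\beta(\lambda)}r,\qquad \ip{Bb}b\geq\frac{\tr B}{480\,r},
\]
where $C_1=7680$.
\end{lemma}

\begin{proof}
If $\K=\C$, regard $H$ as a real space and apply Lemma~\ref{l:random} to the real $\lambda$-system formed by the vectors $v_i$ and $\sqrt{-1}\,v_i$. For either field we obtain a random vector with $\|g\|_*^2\leq16\beta(\lambda)$.

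Let $\epsilon=\dim_\R\K$, and define two seminorms by
\[
p_1(g)^2=\frac{|g|^2}{\epsilon r},\qquad p_2(g)^2=\frac{\ip{Bg}g}{\epsilon\tr B}.
\]
For $k=1,2$ we have $\frac1{15}\leq\E p_k^2\leq1$, so $\E(p_k^2-p_1^2/30)\geq\frac1{30}$. Hence some value $g_k$ of $g$ satisfies $p_k(g_k)^2\geq(1+p_1(g_k)^2)/30$. After dividing $g_k$ by $\max\{1,p_1(g_k)\}$, we have
\[
\|g_k\|_*^2\leq16\beta(\lambda),\qquad p_1(g_k)\leq1,\qquad p_k(g_k)\geq30^{-1/2}.
\]

At least one of $g_1$, $g_2$ and $g_1+g_2$ has both seminorms at least $\frac1230^{-1/2}$. Indeed, if $g_1$ and $g_2$ both fail, then $g_1+g_2$ succeeds by the triangle inequality. Call this vector $g_0$. It satisfies $p_1(g_0)\leq2$, $|g_0|^2\geq r/120$ and $\|g_0\|_*^2\leq64\beta(\lambda)$. So $b=g_0/|g_0|$ has both properties.
\end{proof}

\subsection{Shrinking the system}

The next lemma is the main step. The cost of halving $\lambda$ does not depend on the dimension.

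\begin{lemma}\label{l:half}
There are constants $R_0$ and $C_2$ with the following property. Let $(v_i)$ be a $\lambda$-system in a space $H$ of dimension $r$, with $r\lambda\geq R_0$. Then there are orthonormal vectors $b_1,\dots,b_k$, $k\geq0$, such that
\[
\sum_{j=1}^k\|b_j\|_*^2\leq C_2\beta(\lambda)
\]
and the projections of the $v_i$ to $\{b_1,\dots,b_k\}^\perp$ form a $\lambda/2$-system.
\end{lemma}

\begin{proof}
Put $A=3840$. Choose $R_0\geq3$ so large that
\begin{equation}\label{e:R0}
4C_1e^A(\log r)^2\leq r\qquad\text{for all }r\geq R_0 .
\end{equation}
The hypothesis gives $r\geq R_0$ and $e/\lambda\leq r$. Put $\eta=2\lambda^{-1}\log r$.

Suppose that $b_1,\dots,b_t$ have been chosen. Let $P_t$ be the projection onto their orthogonal complement $H_t$, and define
\[
I_t=\{i:|P_tv_i|^2>\lambda/2\},\qquad \Psi_t=\sum_{i\in I_t}e^{\eta|P_tv_i|^2},\qquad \sigma_t=\sum_{s=0}^{t-1}\frac1{r-s}.
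\]
We stop as soon as $I_t$ is empty. We shall maintain the inequality
\begin{equation}\label{e:pot}
\Psi_t\leq r^{4-\sigma_t/960}.
\end{equation}
It holds for $t=0$, because $|I_0|\leq2r/\lambda\leq r^2$ by \eqref{e:trace}, and $e^{\eta\lambda}=r^2$.

Assume that \eqref{e:pot} holds and that $I_t\neq\emptyset$. Then $\Psi_t\geq1$, so $\sigma_t\leq A$. Also $r-t\geq1$. Since $\sigma_t\geq\log\frac{r+1}{r-t+1}$, it follows that
\begin{equation}\label{e:dim}
r-t\geq\tfrac12e^{-A}r .
\end{equation}
Apply Lemma~\ref{l:one} in $H_t$ to the $\lambda$-system $(P_tv_i)$ and the operator
\[
Bu=\sum_{i\in I_t}e^{\eta|P_tv_i|^2}\ip u{P_tv_i}\,P_tv_i ,
\]
whose trace is at least $\lambda\Psi_t/2$. Let $b_{t+1}$ be the resulting unit vector, and put $x_i=|\ip{b_{t+1}}{v_i}|^2$. Then $|P_{t+1}v_i|^2=|P_tv_i|^2-x_i$, so $I_{t+1}\subset I_t$. By \eqref{e:dim} and \eqref{e:R0},
\[
\eta x_i\leq\frac{2\log r}{\lambda}\cdot\frac{C_1\lambda\log(e/\lambda)}{r-t}\leq\frac{4C_1e^A(\log r)^2}{r}\leq1 .
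\]
Since $e^{-y}\leq1-y/2$ on $[0,1]$, we get
\[
\Psi_{t+1}\leq\Psi_t-\frac\eta2\ip{Bb_{t+1}}{b_{t+1}}\leq\Psi_t\Big(1-\frac{\log r}{960(r-t)}\Big).
\]
This gives \eqref{e:pot} for $t+1$.

The process stops at some $k\leq r$. If $k\geq1$, then $\sigma_{k-1}\leq A$ and hence $\sigma_k\leq A+1$. Therefore
\[
\sum_{j=1}^k\|b_j\|_*^2\leq C_1\beta(\lambda)\sigma_k\leq C_1(A+1)\beta(\lambda).\qedhere
\]
\end{proof}

When the dimension is too small for Lemma~\ref{l:half}, a random basis is good enough.

\begin{lemma}\label{l:small}
Let $(v_i)$ be a $\lambda$-system in a space $H$ of dimension $r\geq1$, with $r\lambda<R_0$. Then $H$ has an orthonormal basis with $\sum_j\|b_j\|_*^2\leq C_3\beta(\lambda)$.
\end{lemma}

\begin{proof}
Let $g$ be a standard real or complex Gaussian vector in $H$, so that $\E|g|^2=r$. Then $b=g/|g|$ is uniform on the unit sphere and independent of $|g|$. Jensen's inequality in the variable $|g|^2$ gives
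\[
\E\exp\Big(\frac{r|\ip b{v_i}|^2}{4\lambda}\Big)\leq\E\exp\Big(\frac{|\ip g{v_i}|^2}{4\lambda}\Big)\leq\sqrt2 .
\]
By \eqref{e:trace}, at most $r^2/\lambda\leq R_0^2\lambda^{-3}$ indices have $|v_i|^2>\lambda/r$. The others satisfy $|\ip b{v_i}|^2\leq\lambda/r$. A second use of Jensen's inequality yields
\[
\E\|b\|_*^2\leq\frac{4\lambda}r\log\big(2+\sqrt2R_0^2\lambda^{-3}\big)\leq C_3\frac{\beta(\lambda)}r .
\]
Every vector of a Haar distributed orthonormal basis has the law of $b$. Summing over the basis proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t:flat}}

The last ingredient is Olevskii's use of the Haar matrix \cite{Ol}.

\begin{lemma}\label{l:haar}
Let $M=2^p$, and let $u_0,\dots,u_{M-1}$ be orthonormal. Their span has an orthonormal basis each of whose elements has the form
\[
M^{-1/2}u_0+\sum_{t=1}^{M-1}c_tu_t,\qquad \sum_{t=1}^{M-1}|c_t|\leq1+\sqrt2 .
\]
\end{lemma}

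\begin{proof}
The Haar basis $\chi_0,\dots,\chi_{M-1}$ of $\R^M$ consists of the constant vector $\chi_0=M^{-1/2}$ and, for each dyadic block of length $2^k$ with $1\leq k\leq p$, the vector equal to $\pm2^{-k/2}$ on the two halves of the block and zero elsewhere. Take the vectors $\sum_t\chi_t(a)u_t$, $1\leq a\leq M$. Each $a$ lies in one block of each length, and $\sum_{k\geq1}2^{-k/2}=1+\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
The vectors with $|v_i|^2\leq\lambda/d$ satisfy the conclusion for every basis, provided $C_0\geq1$. Discard them. By \eqref{e:trace} only finitely many vectors remain, so we have a $\lambda$-system.

Apply Lemma~\ref{l:half} repeatedly, passing each time to the orthogonal complement of the vectors chosen so far. After $k$ applications we have a $2^{-k}\lambda$-system in the remaining subspace. Eventually the dimension $r$ of that subspace satisfies $r2^{-k}\lambda<R_0$. If $r\geq1$ we then finish with Lemma~\ref{l:small}. By \eqref{e:sum} we obtain an orthonormal basis $u_1,\dots,u_d$ of $H$ with
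\[
\sum_{j=1}^d\|u_j\|_*^2\leq d\kappa^2,\qquad \kappa^2=\frac{4(C_2+C_3)\beta(\lambda)}d .
\]

Call $j$ bad if $\|u_j\|_*>2\kappa$, and good otherwise. For bad $j$, let $M_j$ be the least power of two with $M_j\geq\|u_j\|_*^2/(4\kappa^2)$. Then $M_j\leq\|u_j\|_*^2/(2\kappa^2)$, so the sum of the $M_j$ is at most $d/2$. We can therefore form disjoint groups of indices, one for each bad $j$, consisting of $j$ and $M_j-1$ good indices.

Apply Lemma~\ref{l:haar} to each group, with the bad vector in the role of $u_0$, and leave the other basis vectors unchanged. Every vector $b$ of the new orthonormal basis satisfies
\[
\|b\|_*\leq2\kappa+2(1+\sqrt2)\kappa\leq7\kappa .\qedhere
\]
\end{proof}

\section{Uniformly bounded bases on CR manifolds}\label{s:CR}

\subsection{Subspaces of a Fourier component}

We first restate the case $\lambda=1$ of Theorem~\ref{t:flat} for spaces of functions.

\begin{lemma}\label{l:crit}
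Let $V$ be a Hilbert space of $\K$-valued functions, of dimension $d<\infty$. Suppose that $(\ell_i)$ is a countable family of linear functionals with
\begin{equation}\label{e:crit}
\sum_i|\ell_i(u)|^2\leq\Lambda\|u\|^2,\qquad \sup|u|\leq D\sup_i|\ell_i(u)|\qquad(u\in V).
\end{equation}
Then $V$ has an orthonormal basis with $\sup|f_j|^2\leq C_0D^2\Lambda/d$ for all $j$.
\end{lemma}

\begin{proof}
Write $\Lambda^{-1/2}\ell_i=\ip{\cdot}{v_i}$ and apply Theorem~\ref{t:flat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sub}]
Choose finitely many charts as in Theorem~\ref{t:BRT}, each of the form $\{|z_j|<3\varepsilon,\ |\theta|<\delta\}$ and relatively compact in a larger chart, such that the sets $\{|z_j|<\varepsilon,\ |\theta|<\delta\}$ cover $X$. Constants in this proof do not depend on $m$.

Fix one chart and put $r=\varepsilon/\sqrt m$. Let $a$ range over the points of the lattice $\frac r2(\Z+i\Z)^{n-1}$ with $|a_j|<2\varepsilon$ for all $j$. The polydiscs $\Delta(a,r)$ lie in the chart and have bounded overlap. The polydiscs $\Delta(a,r/2)$ cover $\{|z_j|<\varepsilon\}$.

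Write $u\in H^0_{b,m}(X)$ as in \eqref{e:local}, and define coefficients $c_{a,\alpha}(u)$ by
\[
h_a(z):=h(z)\,e^{-m\varphi(a)-2m\sum_j\varphi_{z_j}(a)(z_j-a_j)}=\sum_\alpha c_{a,\alpha}(u)\Big(\frac{z-a}r\Big)^\alpha .
\]
By Taylor's formula, $|u|=|h_a|e^{O(m|z-a|^2)}$. Thus $|u|$ and $|h_a|$ are comparable on $\Delta(a,r)$.

Put $\ell_{a,\alpha}=2^{-|\alpha|/2}c_{a,\alpha}$. Since $\prod_j(\alpha_j+1)\leq2^{|\alpha|}$, the orthogonality of monomials gives
\[
\sum_\alpha|\ell_{a,\alpha}(u)|^2\leq\frac1{(\pi r^2)^{n-1}}\int_{\Delta(a,r)}|h_a|^2\leq Cm^{n-1}\int_{\Delta(a,r)}|u|^2 .
\]
The function $|u|$ does not depend on $\theta$. Summing over $a$ and over the charts, we get the first inequality in \eqref{e:crit} with $\Lambda=Cm^{n-1}$.

On $\Delta(a,r/2)$ we have
\[
|u|\leq C\sum_\alpha2^{-|\alpha|}|c_{a,\alpha}(u)|\leq C\Big(\sum_\alpha2^{-|\alpha|/2}\Big)\sup_\alpha|\ell_{a,\alpha}(u)| .
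\]
This is the second inequality in \eqref{e:crit}, with $D$ independent of $m$. Both inequalities hold on every subspace $V$, and Lemma~\ref{l:crit} applies.
\end{proof}

The two inequalities also show that $\sup_X|u|^2\leq Cm^{n-1}\|u\|^2$ on $H^0_{b,m}(X)$, that is,
\begin{equation}\label{e:diag}
S_m(x,x)\leq Cm^{n-1}\qquad(x\in X).
\end{equation}

\subsection{Boundedness and equidistribution}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We assume that the action is effective. By Theorem~\ref{t:HHL}(1), \eqref{e:diag} and dominated convergence, there is $c_X>0$ such that
\begin{equation}\label{e:weyl}
\frac{d_m}{m^{n-1}}\to c_X,\qquad \frac1{d_m}\int_AS_m(x,x)\,dv_X\to\mu_X(A)
\end{equation}
for every Borel set $A$. Theorem~\ref{t:sub} therefore already gives uniformly bounded bases. It remains to obtain equidistribution at the same time.

Fix a metric on $Y=X/S^1$, and measure diameters of invariant sets in $Y$. Let $0<\delta\leq\frac1{16}$. The constant $C_4$ below depends only on $X$ and $dv_X$. The $O(m^{-\infty})$ terms, and the meaning of ``$m$ large'', may depend on $\delta$.

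\emph{Step 1: a partition.} There are an integer $L$ and disjoint compact invariant sets $A_1,\dots,A_L$ of diameter less than $\delta$ with
\begin{equation}\label{e:part}
\mu_X(A_q)\geq\frac{1-\delta}L .
\end{equation}
To see this, split $Y$ into $J$ Borel sets of diameter less than $\delta$, and take an integer $L_0\geq2J/\delta$. The image of $\mu_X$ on $Y$ has no atoms. So we can cut from these sets $L\geq L_0-J$ disjoint pieces of measure $1/L_0$. Shrink each piece to a compact set of measure at least $(1-\delta/2)/L_0$, and take preimages in $X$.

Choose disjoint invariant open sets $U_q\supset A_q$ of diameter less than $2\delta$.

\emph{Step 2: localized subspaces.} Let $T_qu=S_m(1_{A_q}u)$, as an operator on $H^0_{b,m}(X)$. Its eigenvalues lie in $[0,1]$. Its trace is $(\mu_X(A_q)+o(1))d_m$ by \eqref{e:weyl}. At least $\tr T_q-d_m/m$ eigenvalues are therefore at least $1/m$. For $m$ large this number is at least
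\[
k=\lfloor(1-2\delta)d_m/L\rfloor .
\]
Let $V_q$ be spanned by $k$ orthonormal eigenvectors with eigenvalues at least $1/m$.

Each $u\in V_q$ equals $T_qw$ for some $w$ with $\|w\|\leq m\|u\|$. By Theorem~\ref{t:HHL}(2),
\[
\sup_{X\setminus U_q}|u|=O(m^{-\infty})\|u\| .
\]
By Theorem~\ref{t:sub} and \eqref{e:weyl}, $V_q$ has an orthonormal basis $u_{q,1},\dots,u_{q,k}$ bounded by $C_4\sqrt L$.

The Gram matrix $G$ of all the $u_{q,t}$ has size at most $d_m$ and equals $I+O(m^{-\infty})$. Applying $G^{-1/2}$ makes the whole family orthonormal and changes each element by $O(m^{-\infty})$ in sup norm. We keep the same notation for the new family.

\emph{Step 3: spreading the mass.} For $1\leq s\leq L$ and $1\leq t\leq k$ put
\[
g_{s,t}=L^{-1/2}\sum_{q=1}^Le^{2\pi isq/L}u_{q,t}.
\]
These functions are orthonormal. At each point of $X$, all terms of the sum but at most one are $O(m^{-\infty})$. Hence $|g_{s,t}|\leq C_4+1$ for $m$ large.

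Let $g=\sum_tc_tg_{s,t}$, with $s$ fixed and $\|g\|\leq1$. Each function $\sum_tc_tu_{q,t}$ has norm $\|g\|$ and is $O(m^{-\infty})$ outside $U_q$. Thus, uniformly in $g$,
\begin{equation}\label{e:mass}
\int_{U_q}|g|^2\,dv_X=\frac{\|g\|^2}L+O(m^{-\infty})\qquad(1\leq q\leq L).
\end{equation}

\emph{Step 4: completing the basis.} Let $V_0$ be the orthogonal complement of all the $g_{s,t}$ in $H^0_{b,m}(X)$. Then
\[
2\delta d_m\leq\dim V_0\leq2\delta d_m+L .
\]
By Theorem~\ref{t:sub}, after enlarging $C_4$, the space $V_0$ has an orthonormal basis bounded by $C_4\delta^{-1/2}$.

Let $M$ be the power of two with $\frac1{16\delta}<M\leq\frac1{8\delta}$. Form disjoint groups, each made of $M-1$ functions $g_{s,t}$ with a common value of $s$. For $m$ large the number of groups available is
\[
L\Big\lfloor\frac k{M-1}\Big\rfloor\geq7\delta d_m-2L\geq\dim V_0 .
\]
Assign a different group to each basis vector of $V_0$. Apply Lemma~\ref{l:haar} to each such vector and its group, with the vector of $V_0$ in the role of $u_0$. Leave the unused $g_{s,t}$ unchanged.

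We obtain an orthonormal basis of $H^0_{b,m}(X)$. Each of its elements $f$ satisfies
\begin{equation}\label{e:bound}
\sup_X|f|\leq4C_4+(1+\sqrt2)(C_4+1).
\end{equation}
Moreover $\|f-g\|\leq M^{-1/2}\leq4\sqrt\delta$ for some $g$ as in Step 3.

\emph{Step 5: conclusion.} Since $|f|^2dv_X$ and $\mu_X$ are invariant, it is enough to test against an invariant continuous function $a$ with $|a|\leq1$. Let $\omega_a$ be its modulus of continuity on $Y$, and choose points $x_q\in A_q$. By \eqref{e:mass} and \eqref{e:part}, both $\int a|f|^2dv_X$ and $\int a\,d\mu_X$ differ from $L^{-1}\sum_qa(x_q)$ by at most
\[
\omega_a(2\delta)+C\sqrt\delta .
\]
Here $C$ is absolute, and the estimate holds for $m\geq m(\delta)$, where $m(\delta)$ does not depend on $a$ or $f$.

The bound \eqref{e:bound} does not depend on $\delta$. Now let $\delta=\delta_m$ tend to zero so slowly that $m\geq m(\delta_m)$ for all but finitely many $m$. For the remaining $m$ take arbitrary orthonormal bases.
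\end{proof}

\subsection{Line bundles and equivariant embeddings}

\begin{proof}[Proof of Corollary~\ref{c:line}]
Let $\dim M=n-1$, and let $X$ be the unit circle bundle of $L^*$. Give $X$ the volume form obtained from that of $M$ and the probability measure on the fibres. Sections of $L^m$ correspond to elements of $H^0_{b,m}(X)$, and this correspondence preserves pointwise norms and inner products. Since $L$ is ample, $d_m\geq cm^{n-1}$ for large $m$. Apply Theorem~\ref{t:sub}.
\end{proof}

If the metric has positive curvature, Theorem~\ref{t:main} shows that these bases can also be chosen to equidistribute with respect to the curvature volume form.

\begin{proof}[Proof of Corollary~\ref{c:embed}]
By \cite[Theorem 1.2]{HHL}, there is a CR embedding of $X$ whose components lie in finitely many spaces $H^0_{b,m}(X)$ with $m>m_0$. Let the components of $\Phi$ be all the elements of the bases given by Theorem~\ref{t:main} for these spaces. They are orthonormal, because different Fourier components are orthogonal. The original embedding is the composition of $\Phi$ with a linear map. Hence $\Phi$ is an embedding.
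\end{proof}

\subsection{Spheres}

\begin{proof}[Proof of Theorem~\ref{t:sphere}]
Let $f\in\mathcal P_m(\C^n)$, and let $x,\xi\in\C^n$ be orthonormal. The coefficient of $e^{i\theta}$ in $f(x\cos t+e^{i\theta}\xi\sin t)$ is $\cos^{m-1}t\,\sin t\;\partial_\xi f(x)$. Taking $\sin^2t=1/m$ gives the classical Bernstein inequality
\begin{equation}\label{e:bern}
|\partial_\xi f(x)|\leq\sqrt{em}\,\|f\|_\infty .
\end{equation}

\emph{The upper bound.} By \eqref{e:bern}, $|f|$ is Lipschitz with constant $\sqrt{em}\,\|f\|_\infty$ for the distance $\arccos|\ip xy|$ on $\C\mathbb P^{n-1}$. Put $\delta=1/(4\sqrt m)$. Let the unit vectors $x_i$ represent a maximal $\delta$-separated set. Then
\begin{equation}\label{e:net}
\|f\|_\infty\leq2\max_i|f(x_i)| .
\end{equation}

The sets $B_i=\{y\in S^{2n-1}:|\ip y{x_i}|>\cos(\delta/2)\}$ are disjoint, and each has measure $\sin^{2n-2}(\delta/2)\geq(256m)^{1-n}$. Take unitary coordinates with $x_i$ as first basis vector. Distinct monomials are orthogonal on $B_i$, and the coefficient of $y_1^m$ in $f$ is $f(x_i)$. Since $\cos^{2m}(\delta/2)\geq\frac12$, we get
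\[
\int_{B_i}|f|^2\geq|f(x_i)|^2\int_{B_i}|y_1|^{2m}\geq\frac{|f(x_i)|^2}{\Lambda},\qquad\Lambda=2(256m)^{n-1}.
\]

Define $v_i$ by $\ip f{v_i}=\Lambda^{-1/2}f(x_i)$. These vectors satisfy the first condition in \eqref{e:system}. By unitary invariance $S_m(x,x)=d_m$, so $|v_i|^2=\lambda:=d_m/\Lambda$. Also $d_m\geq m^{n-1}/(n-1)!$, so $1/\lambda\leq(256n)^n$. Theorem~\ref{t:flat} and \eqref{e:net} give an orthonormal basis with
\[
\|f_j\|_\infty^2\leq4C_0\frac{\Lambda\lambda}{d_m}\log(e/\lambda)=4C_0\log(e/\lambda)\leq Cn\log n .
\]

\emph{The lower bound.} From $\|z^\alpha\|^2=(n-1)!\,\alpha!/(n-1+|\alpha|)!$ we obtain
\[
\sum_j\|\partial_{z_j}f\|^2=m(m+n-1)\|f\|^2 .
\]
At each point $x$ of the sphere, Euler's identity and \eqref{e:bern} give
\[
\sum_j|\partial_{z_j}f(x)|^2\leq m^2|f(x)|^2+em\|f\|_\infty^2 .
\]
Integrating, we find $(n-1)\|f\|^2\leq e\|f\|_\infty^2$.
\end{proof}

The lower bound shows that the logarithm in Theorem~\ref{t:flat} cannot be omitted. Without it, the first half of the proof would give a bound independent of $n$.

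\subsection{Two applications outside CR geometry}

Marzo and Ortega-Cerd\`a \cite{MO} also proved their $(1-\varepsilon)$ theorem for polynomials of degree at most $k$ on a real sphere. The next result gives full bases there, and on every closed manifold. It makes no claim about a single eigenspace.

\begin{corollary}
Let $M$ be a closed Riemannian manifold. For $R\geq1$, let $E_R$ be the real span of the Laplace eigenfunctions with eigenvalues at most $R^2$. Then $E_R$ has an orthonormal basis bounded by a constant independent of $R$.
\end{corollary}

\begin{proof}
Let $\nu=\dim M$. Weyl's law gives $\dim E_R\geq cR^\nu$, and elliptic regularity gives $\|u\|_{H^j}\leq C_jR^j\|u\|$ on $E_R$. Take a finite partition of unity $(\chi_p)$ subordinate to charts. Take $\psi\in C_0^\infty((-\pi,\pi)^\nu)$ equal to $1$ on $[0,1]^\nu$. For $a\in\Z^\nu$ put
\[
u_{p,a}(y)=\psi(y)\,(\chi_pu)\big((a+y)/R\big).
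\]
Let the functionals $\ell_i$ be the real and imaginary parts of the weighted Fourier coefficients $(1+|k|)^{\nu+1}\widehat{u_{p,a}}(k)$, $k\in\Z^\nu$. Then
\[
\sum_i|\ell_i(u)|^2\leq C\sum_{p,a}\|u_{p,a}\|_{H^{\nu+1}}^2\leq CR^\nu\sum_{j\leq\nu+1}R^{-2j}\|u\|_{H^j}^2\leq CR^\nu\|u\|^2 .
\]
Since $\sum_k(1+|k|)^{-\nu-1}<\infty$, we also have $\sup|u|\leq C\sup_i|\ell_i(u)|$. Apply Lemma~\ref{l:crit}.
\end{proof}

The last statement answers the finite-dimensional form of a question of Olevskii on Gram matrices; see \cite{Ol,Ka}.

\begin{corollary}
Every positive semidefinite $N\times N$ matrix over $\K$ of operator norm at most one is the Gram matrix of $N$ functions bounded by $\sqrt{C_0}$ on the uniform probability space with $N$ points.
\end{corollary}

\begin{proof}
Choose $v_1,\dots,v_N\in\K^N$ with the given Gram matrix. They form a $1$-system. Let $(b_j)$ be the basis given by Theorem~\ref{t:flat}, and put $f_i(j)=\sqrt N\,\ip{v_i}{b_j}$.
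\end{proof}

\end{document}
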